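\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cN}{\mathcal N}
\newcommand{\om}{\omega}
\newcommand{\mek}{\preccurlyeq}
\newcommand{\dn}{{\downarrow}}
\newcommand{\res}{{\restriction}}
\newcommand{\we}{{}^\frown}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\non}{\mathrm{non}}

\begin{document}

\title{When a partial Borel order is countably cofinal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Borel partial order can fail to have a countable cofinal subset
for only two reasons: either some Borel probability measure vanishes
on all its principal initial segments, or the order contains a
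continuous Tukey copy of the dominance order on $\om^\om$. This
theorem extends both Silver's theorem for Borel equivalence relations
and the countable cofinality of Borel linear orders. It is not
provable in Zermelo set theory with choice.
\end{abstract}

\section*{Notation}

A \emph{quasi-order} is a reflexive transitive relation. Let $\mek$ be
a quasi-order on $X$. The sets $\dn y=\{x:x\mek y\}$ are its
\emph{segments}. A set is \emph{$\sigma$-bounded} if countably many
segments cover it. The \emph{cofinality} of $\mek$ is the least number
of segments covering $X$, and $\mek$ is \emph{countably cofinal} if
$X$ is $\sigma$-bounded.

We put $\cN=\om^\om$ and $[s]=\{a\in\cN:s\subset a\}$ for
$s\in\om^{<\om}$. The \emph{dominance order} on $\cN$ is given by
$a\le^*b$ iff $a(n)\le b(n)$ for all large $n$. A subset of $\cN$ is
\emph{dominated} if it is $\le^*$-bounded, or equivalently, covered by
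a $\sigma$-compact set. As usual $\mathfrak d$ is the cofinality of
$\le^*$, and $\mathfrak b$ is the least size of a non-dominated set.
A \emph{closed copy} is a closed subset of $\cN$ homeomorphic to
$\cN$. Neither a closed copy nor a comeager set is dominated.

\begin{definition}
A \emph{Tukey copy of the dominance order} in $\langle X;\mek\rangle$
is a map $F:\cN\to X$ such that $F^{-1}(\dn y)$ is dominated for every
$y\in X$.
\end{definition}

The following classical facts can be found in
\cite[\S\S16--18, 21, 29]{ke}.
\begin{itemize}
\item[(A)] Measure and category quantifiers preserve Borel sets.
\item[(B)] (Jankov, von Neumann.) A Borel relation between Polish
spaces, with all sections non-empty, is uniformized by a function
which is both universally and Baire measurable. Such a function is
continuous on a dense $G_\delta$ set.
\item[(C)] (Kechris, Saint Raymond.) An analytic subset of $\cN$ is
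either dominated or includes a closed copy.
\end{itemize}

\section*{Introduction}

Borel quasi-orders without perfect antichains are well understood.
Equivalence relations of this kind have countably many classes, by
Silver \cite{si}. Borel linear orders are countably cofinal, by
Harrington and Shelah \cite{hs}. In general such a \emph{thin} order is
a countable union of chains, by Harrington, Marker, and Shelah
\cite{hms}, and so it is countably cofinal as well.

Much less is known about arbitrary Borel orders. Kanovei \cite{k98}
found the obstruction to their Borel linearization, and there are
dichotomies for order dimension \cite{rx} and for chain conditions
\cite{hmp}. The cofinal structure has been studied mainly for orders
tied to a topology, such as ideals on $\om$ \cite{lv,hrz} and basic
orders \cite{st}. In those settings the segments are closed, which
already fails for the dominance order, the standard non-thin example.

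We determine what makes the cofinality of an arbitrary Borel
quasi-order uncountable. The dominance order is one of exactly two
causes, and the other is measure.

\begin{theorem}[The main result]\label{main}
Let $\mek$ be a Borel quasi-order on a Polish space $X$. Then either
\begin{itemize}
\item[\rm(I)] $\mek$ is countably cofinal,
\end{itemize}
or at least one of the following holds:
\begin{itemize}
\item[\rm(II)] there is a Borel probability measure on $X$ for which
every segment is null;
\item[\rm(III)] there is a continuous Tukey copy $F:\cN\to X$ of the
dominance order.\footnote{By (C) every Borel map on $\cN$ is
continuous on a closed copy. Hence (III), like (I) and (II), depends
only on the Borel structure of $X$, and the theorem applies to orders
on Borel sets.}
\end{itemize}
Condition {\rm(I)} excludes the other two, and neither of these can be
omitted.
\end{theorem}

Thus, unless $\mek$ is countably cofinal, any extension of the universe
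which has a random real and an unbounded real has a point lying below
no old point. In case (II) the comparable pairs form a null set, and in
case (III} their preimages form a meager set. Either way Mycielski's
theorems give a perfect antichain, so we recover the countable
cofinality of thin orders, including Silver's theorem for Borel
relations.

\begin{corollary}\label{card}
If a Borel quasi-order is not countably cofinal, then its cofinality
is at least $\min\{\mathfrak d,\cov(\mathrm{null})\}$, and it has a
subset of size at most $\max\{\mathfrak b,\non(\mathrm{null})\}$ which
is not $\sigma$-bounded. In particular, under Martin's Axiom the
cofinality of a Borel quasi-order is countable or equal to
$2^{\aleph_0}$.
\end{corollary}

\begin{proof}
A measure as in (II) has no atoms, so it gives the bounds
$\cov(\mathrm{null})$ and $\non(\mathrm{null})$. A map as in (III)
gives $\mathfrak d$ and $\mathfrak b$.
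\end{proof}

The next corollary says that the dominance order is minimal among
Borel orders of uncountable cofinality.

\begin{corollary}\label{min}
Let $\mek$ be Borel. Suppose that there is a Borel map
$\phi:X\to\cN$ under which dominated sets have $\sigma$-bounded
preimages. Then either $\mek$ is countably cofinal, or {\rm(III)}
holds and the cofinality of $\mek$ is $\mathfrak d$.
\end{corollary}

\begin{proof}
Every probability measure on $\cN$ is concentrated on a dominated set,
so (II) fails. Also $\phi$ shows that the cofinality is at most
$\mathfrak d$.
\end{proof}

The proof of Theorem~\ref{main} has two parts. First we make all
segments meager. This rests on Stern's method \cite{ste} of counting
the Borel sets of bounded rank which occur in generic extensions; see
also Hjorth \cite{hj}, and Kanovei \cite{k10} for a related result on
chains in Borel orders. Then, assuming that (II) fails, we convert
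meagerness into domination. The minimax step in this part is borrowed
from the theory of forecast testing (Foster and Vohra \cite{fv},
Sandroni \cite{sa}). A Baire category construction makes it available
for arbitrary Borel dependence on the forecast.

The first part uses uncountably many iterations of the power set.
Section~\ref{lim} shows that Zermelo set theory is not enough, and that
the theorem fails for analytic and for coanalytic orders.

\section{Incompatibility}\label{inc}

Countably many null sets do not cover $X$, and countably many
dominated sets do not cover $\cN$. So (I) excludes (II) and (III).

The dominance order satisfies (III) but not (II). An example in the
other direction is the polynomial growth ideal, known from
\cite{lv,hrz}. Let $I_n=[2^n,2^{n+1})$, let $P_r$ be the compact set of
all $x\subseteq\om$ with $|x\cap I_n|\le n^r$ for all $n\ge2$, and
order $P=\bigcup_rP_r$ by inclusion. Choosing one point from each $I_n$
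uniformly and independently, we get a measure as in (II).

To see that (III) fails, let $F:\cN\to P\subseteq2^\om$ be continuous.
By the Baire category theorem $F$ maps some basic open set
$U_\emptyset$ into a single $P_r$. Enumerate $\om^{<\om}$ as
$s_0,s_1,\dots$ so that each sequence precedes its extensions. Given
$U_s=[t]$, pick $a_m\in[t\we m]$ for each $m$, and let $z_s\in P_r$ be
a cluster point of the sequence $F(a_m)$. For each immediate extension
$s_j$ of $s$ choose a new $m$ and a basic open set
$U_{s_j}\subseteq[t\we m]$ on which $F(a)$ agrees with $z_s$ below
$2^{j+1}$.

Then $C=\bigcap_n\bigcup_{|s|=n}U_s$ is a closed copy. If $a\in C$ and
$n\ge2$, then $F(a)\cap I_n=z_{s_i}\cap I_n$ for some $i<n$: consider
the first $s_j$ with $j\ge n$ on the branch leading to $a$. Hence
$y=\bigcup_{a\in C}F(a)$ lies in $P_{r+1}$, and $F^{-1}(\dn y)$ is not
dominated.

\section{The dichotomy}\label{dich}

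Until the end of Section~\ref{points} we assume that $\mek$ is Borel
and not countably cofinal. We may take $X=\cN$, since each of
(I)--(III) passes to $\mek$ from its pullback under a continuous
surjection $\cN\to X$.

Let $Y=X^\om$. For $x\in X$ and $u,v\in Y$ define
\[
x\mek v\iff\exists j\;\,x\mek v(j),\qquad
u\mek v\iff\forall i\;\,u(i)\mek v,
\]
and put $\dn v=\{x\in X:x\mek v\}$. This gives a Borel quasi-order on
$Y$ in which every countable set has an upper bound. Write $u\prec v$
if $u\mek v$ and $v\not\mek u$. Our assumption says that
\begin{equation}\label{nomax}
\forall u\in Y\ \exists v\in Y\ (u\prec v).
\end{equation}

\noindent\textbf{\textit{Case 1:}} some Borel probability measure $\mu$
on $X$ has $\mu(\dn v)<1$ for all $v\in Y$.

\smallskip
The supremum of the numbers $\mu(\dn v)$ is attained at some $v_0$.
The normalized restriction of $\mu$ to $X\setminus\dn v_0$
witnesses~(II).

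\medskip
\noindent\textbf{\textit{Case 2:}} every Borel probability measure on
$X$ is concentrated on a set of the form $\dn v$.

\smallskip
Applying this to each coordinate, we obtain:
\begin{equation}\label{meas}
\parbox{0.82\textwidth}{for every Borel probability measure on $Y$
there is $v\in Y$ such that $u\mek v$ for almost all $u$.}
\end{equation}
We shall derive (III). The hypothesis of Case 2 is not needed until
Section~\ref{fore}.

\section{Types of forcing conditions}\label{types}

Let $\mathcal U$ be the standard countable base of clopen sets of $Y$.
It is convenient to put $\mathbf\Pi^0_0=\mathcal U$. Then, for
$0<\xi<\om_1$, the $\mathbf\Pi^0_\xi$ sets are the complements of
countable unions of sets from $\bigcup_{\eta<\xi}\mathbf\Pi^0_\eta$.
Borel sets are reinterpreted in generic extensions through their codes.

Let $Q$ be a forcing notion, $\tau$ a $Q$-name for a point of $Y$, and
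$q\in Q$. Define
\begin{align*}
\tp_0(Q,\tau,q)&=\{U\in\mathcal U:q\Vdash\tau\in U\},\\
\tp_\xi(Q,\tau,q)&=\{\langle\eta,\tp_\eta(Q,\tau,r)\rangle:
\eta<\xi,\ r\le q\}\qquad(\xi>0).
\end{align*}
By induction on $\xi$, all values of $\tp_\xi$ lie in one \emph{set},
which does not depend on $Q,\tau,q$. The definition is absolute
between the universe $V$ and its generic extensions, because the
relation $q\Vdash\tau\in U$ is.

\begin{lemma}[after Stern \cite{ste}]\label{type}
If $\tp_\xi(Q,\tau,q)=\tp_\xi(Q',\tau',q')$ and $B\subseteq Y$ is
$\mathbf\Pi^0_\xi$, then $q\Vdash\tau\in B$ iff
$q'\Vdash\tau'\in B$.
\end{lemma}

\begin{proof}
This is clear for $\xi=0$. Let $B=Y\setminus\bigcup_nB_n$, where $B_n$
is $\mathbf\Pi^0_{\eta_n}$ and $\eta_n<\xi$. If $q$ does not force
$\tau\in B$, then some $r\le q$ forces $\tau\in B_n$ for some $n$.
There is $r'\le q'$ with the same $\eta_n$-type as $r$. By induction
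$r'\Vdash\tau'\in B_n$, so $q'$ does not force $\tau'\in B$. The
converse is symmetric.
\end{proof}

\section{Making the segments meager}\label{meager}

\begin{proposition}\label{cat}
There is a continuous map $F:\cN\to X$ such that $F^{-1}(\dn y)$ is
meager for every $y\in X$.\footnote{So the cofinality in
Corollary~\ref{card} is also at least $\cov(\mathrm{meager})$.}
\end{proposition}

\begin{proof}
Call $F:\cN\to\cN$ \emph{Lipschitz} if $F(a)\res n$ depends only on
$a\res n$, for every $n$. Such maps form a Polish space. If the
proposition fails, then
\begin{equation}\label{cohen}
\text{for each Lipschitz $F$ there is $y$ with $F^{-1}(\dn y)$
non-meager.}
\end{equation}
By (A), both \eqref{nomax} and \eqref{cohen} are $\mathbf\Pi^1_2$
statements. By Shoenfield's theorem they hold in all generic
extensions, as does the transitivity of $\mek$. Therefore the following
claim holds in every generic extension of $V$.

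\medskip\noindent
\emph{Claim. Let $Q_n$, $n\in\om$, be countable forcing notions, and
let $\tau_n$ be a $Q_n$-name for a point of $Y$. Then there is
$v\in Y$ such that $Q_n$ forces $\tau_n\prec v$ for every $n$.}

\medskip
First let $Q$ be countable, $q\in Q$, and let $\sigma$ name a point of
$X$. Put $q_\emptyset=q$, and let $q_{s\we k}$, $k\in\om$, list all
extensions of $q_s$ which decide $\sigma(|s|)$. Let $F(a)\res n$ be the
value of $\sigma\res n$ forced by $q_{a\res n}$. By \eqref{cohen} there
are $y$ and $s$ such that $F^{-1}(\dn y)$ is comeager in $[s]$.

Then $q_s\Vdash\sigma\mek y$. Otherwise some $q_{s\we k}$ forces
$\sigma\not\mek y$. Take a Cohen generic $a\in[s\we k]$. The conditions
$q_{a\res n}$ generate a $Q$-generic filter which interprets $\sigma$
as $F(a)$. So $F(a)\not\mek y$, contrary to the choice of $s$.

Thus the conditions which force $\sigma$ below some particular $y$ are
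dense. As $Q$ is countable, it forces $\sigma\mek u$ for a single
$u\in Y$. Applying this to all coordinates of all the $\tau_n$, we find
$u\in Y$ such that each $Q_n$ forces $\tau_n\mek u$. Any $v\succ u$
proves the claim.

\medskip
Fix $0<\xi<\om_1$ such that $\prec$ is $\mathbf\Pi^0_\xi$, and a
cardinal $\theta$ greater than the number of possible values of
$\tp_\xi$. We define $Q_\beta$ and $\tau_\beta$ by recursion on
$\beta<\theta$. Let $Q_\beta$ be a collapse forcing which makes $\beta$
and all $Q_\alpha$, $\alpha<\beta$, countable. By the claim, applied in
the extension, there is a $Q_\beta$-name $\tau_\beta$ for a point of
$Y$ such that, for every $Q_\beta$-generic $H$,
\begin{equation}\label{chain}
V[H]\models\text{``$Q_\alpha$ forces
$\tau_\alpha\prec\tau_\beta[H]$''}\qquad\text{for all }\alpha<\beta.
\end{equation}

Choose $\alpha<\beta<\theta$ with
$\tp_\xi(Q_\alpha,\tau_\alpha,1)=\tp_\xi(Q_\beta,\tau_\beta,1)$, and
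let $H\times H'$ be $Q_\beta\times Q_\beta$-generic. In $V[H]$ apply
Lemma~\ref{type} to the $\mathbf\Pi^0_\xi$ set
$\{u:u\prec\tau_\beta[H]\}$. By \eqref{chain} we obtain
$\tau_\beta[H']\prec\tau_\beta[H]$. The same argument in $V[H']$ gives
$\tau_\beta[H]\prec\tau_\beta[H']$, a contradiction.
\end{proof}

We shall use the proposition in the following form.

\begin{lemma}\label{escape}
There is a continuous $G:\cN\to X$ with the following property. For
every $v\in Y$ there is $e:\om^{<\om}\to\om$ such that
$G(a)\not\mek v$ whenever $a(i)=e(a\res i)$ for infinitely many $i$.
\end{lemma}

\begin{proof}
Let $t_k$, $k\in\om$, list the non-empty members of $\om^{<\om}$. For a
finite or infinite sequence $a$ put
$a^*=t_{a(0)}\we t_{a(1)}\we\cdots$. Let $G(a)=F(a^*)$, where $F$ is
given by Proposition~\ref{cat}. Given $v$, cover $F^{-1}(\dn v)$ by an
increasing sequence of nowhere dense sets $M_i$. Let $e(s)$ be any $k$
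such that $[(s\we k)^*]\cap M_{|s|}=\emptyset$.
\end{proof}

\section{The space of forecasts}\label{fore}

From now on we are in Case 2, and $G$ is as in Lemma~\ref{escape}.

\begin{definition}
A \emph{kernel of level $i$} is a function
$r:\om^i\times\om\to\mathbb Q$ such that each $r(s,\cdot)$ is a
finitely supported probability distribution on $\om$, and $r(s,0)=1$
for all but finitely many $s$. Let $K_i$ be the countable discrete set
of these kernels. A \emph{forecast} is a point of the Polish space
$Z=\prod_iK_i$.
\end{definition}

For $p\in Z$ and $s\in\om^{<\om}$, let $\mu_{p,s}$ be the law of the
random sequence $a\in[s]$ in which $a(i)$, for $i\ge|s|$, has the
conditional distribution $p_i(a\res i,\cdot)$. Put
$\mu_p=\mu_{p,\emptyset}$.

Fix a closed set $R\subseteq\cN\times Y\times\cN$ such that
$G(a)\mek v$ iff $\exists z\,R(a,v,z)$. For $v\in Y$ and $h\in\cN$ let
\[
C(v,h)=\{a:\exists z\,(R(a,v,z)\text{ and }z\le h\text{ pointwise})\}.
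\]
By compactness, the relation $a\in C(v,h)$ is closed in $a,v,h$.

Let $p\in Z$. By the hypothesis of Case 2 there is $v$ such that
$G(a)\mek v$ for $\mu_p$-almost all $a$. Choose the witness $z$
measurably by (B). Its distribution gives mass greater than $1/2$ to
some compact set, so $\mu_p(C(v,h))>1/2$ for some $h$. By (A) and (B)
we can choose such $v=b(p)$ and $h=h(p)$ as Baire measurable functions
of $p$. Put
\[
C_p=C(b(p),h(p)),\qquad w(p,s)=\mu_{p,s}(C_p).
\]
Then $C_p$ is closed, $G(a)\mek b(p)$ for all $a\in C_p$, and
\begin{equation}\label{mart}
w(p,\emptyset)>\tfrac12,\qquad
w(p,s)=\sum_kp_{|s|}(s,k)\,w(p,s\we k).
\end{equation}
Finally, fix dense open sets $O_n\subseteq Z$ such that $b$ and all the
functions $w(\cdot,s)$ are continuous on $Z_0=\bigcap_nO_n$.

\section{The splitting construction}\label{split}

A single set $C_p$ may omit any continuation of $s$ which $p$ considers
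unlikely. We shall choose $p$ at random so that, at certain levels,
every continuation from a prescribed finite list does almost as well
on average as the one drawn by $p$ itself.

To each $N\in\cN$ we assign integers $0=i_0<i_1<\cdots$, called the
\emph{splitting levels}, a kernel $c_i\in K_i$ for every other level
$i$, finite sets $S_n\subseteq\om^{i_n}$, and a Borel probability
measure $\nu_N$ on $Z$. They will satisfy the following requirements.
\begin{itemize}
\item[(i)] $S_n$ depends only on $N\res n$, and the map
$N\mapsto\nu_N$ is Borel.
\item[(ii)] $S_0=\{\emptyset\}$, and $S_{n+1}$ consists of all
$s\in\om^{i_{n+1}}$ such that $s\res i_n\in S_n$, $s(i_n)\le N(n)$, and
$c_i(s\res i,s(i))>0$ for $i_n<i<i_{n+1}$.
\item[(iii)] $\nu_N$-almost every $p$ belongs to $Z_0$ and has
$p_i=c_i$ at all non-splitting levels $i$.
\item[(iv)] If $s\in S_n$ and $k\le N(n)$, then
\[
\int\bigl(w(p,s\we k)-w(p,s)\bigr)\,d\nu_N(p)\ \ge\ -2^{-n-3}.
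\]
\end{itemize}

\subsection*{How such a system yields domination}

\begin{lemma}\label{dom}
For every $v\in Y$ the set
\[
D_v=\{N\in\cN:b(p)\mek v\text{ for $\nu_N$-almost all }p\in Z_0\}
\]
is dominated.
\end{lemma}

\begin{proof}
Let $e$ correspond to $v$ as in Lemma~\ref{escape}. By (i), the number
$\max_{s\in S_n}e(s)$ depends only on $N\res n$. Hence the set of those
$N$ for which $N(n)<\max_{s\in S_n}e(s)$ for all large $n$ is
$\sigma$-compact. Suppose, towards a contradiction, that some
$N\in D_v$ lies outside this set.

For $s\in S_n$ put $k(s)=\min\{e(s),N(n)\}$. For infinitely many $n$
the functions $k$ and $e$ agree on $S_n$. Let $\lambda$ be the law of
the random sequence $a$ in which $a(i_n)=k(a\res i_n)$ for all $n$,
while $a(i)$ is drawn from $c_i(a\res i,\cdot)$ at the other levels.
By (ii) this is well defined and $\sum_{s\in S_n}\lambda([s])=1$. Put
\[
W_n(p)=\sum_{s\in S_n}\lambda([s])\,w(p,s).
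\]
By (iii) and \eqref{mart}, for $\nu_N$-almost all $p$,
\[
W_{n+1}(p)=\sum_{s\in S_n}\lambda([s])\,w(p,s\we k(s)).
\]
So (iv) gives $\int W_{n+1}\,d\nu_N\ge\int W_n\,d\nu_N-2^{-n-3}$. Since
$W_0>1/2$, we have $\int W_n\,d\nu_N\ge1/4$ for all $n$.

As $0\le W_n\le1$, Fatou's lemma shows that $\limsup_nW_n(p)>0$ on a
set of positive $\nu_N$-measure. Since $N\in D_v$, we can fix such a
$p$ with $b(p)\mek v$. For infinitely many $n$ there is then $s\in S_n$
with $\lambda([s])>0$ and $[s]\cap C_p\ne\emptyset$. Both properties
pass to initial parts of $s$, and the sets $S_n$ are finite. By
K\"onig's lemma there is $a\in\cN$ such that every $a\res i_n$ has both
properties.

The first property gives $a(i_n)=k(a\res i_n)$ for all $n$. Hence
$a(i)=e(a\res i)$ for infinitely many $i$, and $G(a)\not\mek v$. The
second gives $a\in C_p$, as $C_p$ is closed. Hence
$G(a)\mek b(p)\mek v$, a contradiction.
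\end{proof}

\subsection*{Building the system}

We also build finite sets $T_n\subseteq\prod_{i<i_n}K_i$. For a finite
sequence $t$ of kernels, $[t]$ denotes the set of forecasts extending
$t$. Start with $i_0=0$ and $S_0=T_0=\{\emptyset\}$.

Suppose that $i_n$, $S_n$, $T_n$ have been defined from $N\res n$. All
choices below are made once for each value of $N\res(n+1)$. Put
$\eps=2^{-n-4}$, $J=S_n\times\{0,\dots,N(n)\}$, and
\[
\Delta(p,s,k)=w(p,s\we k)-w(p,s)\qquad
\text{for }\langle s,k\rangle\in J.
\]

\noindent\textbf{\textit{Step 1.}}
Choose a finite set $A\subseteq K_{i_n}$ with the following property.
For any probability distributions $\pi_s$, $s\in S_n$, on
$\{0,\dots,N(n)\}$ there is $r\in A$ such that
\begin{equation}\label{net}
\sum_k|\pi_s(k)-r(s,k)|\le\eps\qquad\text{for all }s\in S_n.
\end{equation}
This is possible because a finite product of simplices is compact.

\medskip\noindent\textbf{\textit{Step 2.}}
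Call a finite sequence $t$ of kernels \emph{good} if $[t]\subseteq O_n$
and each function $\Delta(\cdot,s,k)$, $\langle s,k\rangle\in J$,
oscillates by at most $\eps$ on $[t]\cap Z_0$. By continuity on $Z_0$,
every sequence has a good extension. Extensions of good sequences are
good. Treating the finitely many pairs $\langle t,r\rangle\in
T_n\times A$ one after another, we find a \emph{single} sequence $c$
such that all the sequences $t\we r\we c$ are good.

Let $T_{n+1}$ be the set of these sequences, and let $i_{n+1}$ be their
common length. The terms of $c$ are the kernels $c_i$,
$i_n<i<i_{n+1}$. Define $S_{n+1}$ by (ii). It is finite because kernels
have finite supports.

\medskip\noindent\textbf{\textit{Step 3.}}
Fix $t\in T_n$, and pick $p^r\in[t\we r\we c]\cap Z_0$ for each
$r\in A$. Consider the finite zero-sum game in which the first player
chooses $r\in A$, the second chooses $\langle s,k\rangle\in J$, and the
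first receives $\Delta(p^r,s,k)$.

A mixed strategy of the second player can be written as
$\pi(s,k)=m(s)\pi_s(k)$, where $m$ and the $\pi_s$ are probability
distributions. Take $r$ as in \eqref{net}. By \eqref{mart}, the
expected payoff of $r$ against $\pi$ is
\[
\sum_sm(s)\sum_k\bigl(\pi_s(k)-r(s,k)\bigr)\,w(p^r,s\we k)\ \ge\ -\eps.
\]
By von Neumann's minimax theorem there is a probability distribution
$\rho_t$ on $A$ such that
\begin{equation}\label{mm}
\sum_{r\in A}\rho_t(r)\,\Delta(p^r,s,k)\ge-\eps\qquad
\text{for all }\langle s,k\rangle\in J.
\end{equation}
This completes stage $n$.

\medskip
Let $\nu_N$ be the probability measure on $Z$ determined by the
equalities
\[
\nu_N([t\we r\we c])=\nu_N([t])\,\rho_t(r)
\]
at all stages. It is concentrated on the forecasts $p$ with
$p\res i_n\in T_n$ for all $n$. These belong to every $O_n$, so (iii)
holds. The mass of a cylinder of length $n$ depends only on $N\res n$,
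which gives (i). Finally, by \eqref{mm} and Step 2, the integral in
(iv) is at least $-2\eps=-2^{-n-3}$.

\section{From sequences to points}\label{points}

The relation $N\in D_v$ is Borel by (i) and (A). By \eqref{meas},
applied to the image of $\nu_N$ under $b$, every $N$ belongs to some
$D_v$. So (B) and (C) give a closed copy $C_\emptyset$ and a continuous
map $\Phi:C_\emptyset\to Y$ with $N\in D_{\Phi(N)}$ for all
$N\in C_\emptyset$. If $\Phi(N)\mek v$ then $N\in D_v$. Hence, by
Lemma~\ref{dom},
\begin{equation}\label{tukey}
\{N\in C_\emptyset:\Phi(N)\mek v\}\text{ is dominated for every }v\in Y.
\end{equation}
It remains to pass from $Y$ to $X$. Let $\Phi_j:C_\emptyset\to X$ be
the coordinates of $\Phi$, and suppose that (III) fails. Then, by (C),
for every $j$ and every closed copy $C\subseteq C_\emptyset$ there is a
closed copy $C'\subseteq C$ which $\Phi_j$ maps into a single segment.

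Define closed copies $C_s$, $s\in\om^{<\om}$, as follows. Partition
$C_s$ into infinitely many non-empty relatively clopen sets of diameter
at most $2^{-|s|}$. Inside the $k$th of them choose a closed copy
$C_{s\we k}$ which $\Phi_{|s|}$ maps into a segment $\dn y_{s\we k}$.
Then $C=\bigcap_n\bigcup_{|s|=n}C_s$ is a closed copy. If $v$
enumerates all the points $y_s$, then $\Phi(N)\mek v$ for all $N\in C$.
This contradicts \eqref{tukey}, so (III) holds.

\hfill$\square$ (Theorem~\ref{main})

\section{The limits of the theorem}\label{lim}

For a countable linear order $L$, let $\mathrm{wf}(L)$ be the length of
its longest well-ordered initial part. We need a standard remark.

\begin{lemma}\label{bound}
Let $t\mapsto L_t$ be a Borel assignment of countable linear orders to
the points of a Polish space. Then $\mathrm{wf}(L_t)$ is bounded below
$\om_1$ on a comeager set, and also on a conull set for any given Borel
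probability measure.
\end{lemma}

\begin{proof}
The set of $t$ such that $L_t$ is well-ordered below its $n$th element
is coanalytic. It has a Borel subset from which it differs by a meager
(respectively, null) set. Apply the boundedness theorem to each of
these Borel sets.
\end{proof}

\subsection*{Analytic and coanalytic orders}

The analytic linear quasi-order $\om_1^x\le\om_1^y$ on $\cN$ is not
countably cofinal. Being linear, it fails (II) by Fubini's theorem and
(III) by the Kuratowski--Ulam theorem.

For a coanalytic example let $X$ be the space of linear orders on
$\om$. Put $x\mek y$ iff either $x=y$, or $y$ is a well-order which is
not isomorphic to an initial part of $x$. Then (I) fails, while (II)
and (III) fail by Lemma~\ref{bound}.

\subsection*{The use of the power set}

Friedman's Borel diagonalization theorem for equivalence relations
\cite{fr} says the following. If $E$ is a Borel equivalence relation on
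a non-empty Polish space $M$, then there is no Borel map $d:M^\om\to M$
such that the class $[d(x)]_E$ depends only on the set
$\{[x(n)]_E:n\in\om\}$ and never belongs to this set. Friedman showed
that this theorem is not provable in ZC, Zermelo set theory with
choice.

\begin{proposition}
In {\rm ZC}, Theorem~\ref{main} implies Friedman's theorem. Hence
Theorem~\ref{main} is not provable in {\rm ZC}.
\end{proposition}

\begin{proof}
Suppose that $E$ and $d$ form a counterexample. Regard $d$ as a map
from non-empty countable sets of classes to classes, and fix a class
$c_0$. A \emph{tower} is a linearly ordered countable set of classes
whose least element is $c_0$, and in which every other element is the
value of $d$ at the set of its predecessors. Towers are coded by the
points of a Borel set.

Let $s\wedge t$ be the longest common initial part of towers $s$ and
$t$. Put $s<t$ iff $t\setminus(s\wedge t)$ has a least element. This
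relation is Borel in the codes. The least element in question must be
$d(s\wedge t)$, so $s<t$ and $t<s$ cannot both hold.

Suppose that $r<s<t$. Then $r\wedge s\ne s\wedge t$, since $s$ has a
least element above the first of these parts but not above the second.
So $r\wedge t$ is the shorter of the two, and in either case $t$ has a
least element above it. Thus $r<t$. It follows that ``$s=t$ or $s<t$''
is a Borel quasi-order on the codes.

For each countable $\alpha>0$, transfinite recursion gives a unique
well-ordered tower $t_\alpha$ of length $\alpha$.\footnote{In ZC,
countable ordinals are represented by well-orders of subsets of $\om$.}
We have $t<t_\alpha$ whenever $\mathrm{wf}(t)<\alpha$. So every
countable set of towers has a strict upper bound, and (I) fails. By
Lemma~\ref{bound}, (II) and (III) fail as well. This contradicts
Theorem~\ref{main}.
\end{proof}

\end{document}
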